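\documentclass[10pt,a4paper]{article}
\usepackage[total={6in,10in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,tikz}
\usepackage[round]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\blk}[2]{\langle #1,#2\rangle}
\newcommand{\pos}[1]{[#1]_+}
\newcommand{\step}[1]{\medskip\noindent\emph{#1.}}

\title{Undecidability of Dynamic Equilibria\\in Series-Parallel Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study dynamic equilibria in the fluid queuing model with one source, one sink, and a constant inflow rate. The derivative of such an equilibrium is a thin flow with resetting. Thin flows can be computed in polynomial time, which was first shown for series-parallel networks and recently for all networks.

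We prove that the equilibrium itself cannot be computed, even in series-parallel networks. There is a fixed two-terminal series-parallel graph on which it is undecidable, given rational capacities and transit times, whether a given particle reaches the sink by a given deadline. The proof composes three networks in series. The first has ten arcs and passes through infinitely many phases in finite time. The second converts this oscillation into a prescribed waveform. The third, driven by the waveform, simulates a counter machine.
\end{abstract}

\section{Introduction}

An equilibrium model of traffic yields predictions only to the extent that its equilibria can be computed. For traffic that varies over time, the basic model is the \emph{fluid queuing model} of \citet{V}. Every arc has a transit time and a capacity, and flow that arrives too quickly waits in a queue. In a \emph{dynamic equilibrium}, all particles travel on quickest paths with respect to the queues they will actually meet.

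\citet{KS} proposed to construct such an equilibrium in \emph{phases}. Within a phase all arrival times change linearly, and their slopes solve a static problem called a \emph{thin flow with resetting}. This leaves two computational questions: how to compute one phase, and how to get past all the phases that precede a given particle. The first now has a complete answer. This paper is about the second.

\paragraph{Related work.}
\citet{CCL} prove that normalized thin flows with resetting exist and have unique labels. For a constant inflow rate, \citet{OSV} show that the arrival times in equilibrium are unique and depend continuously on the network. \citet{K} computes thin flows in two-terminal series-parallel networks in polynomial time, for all flow values at once. \citet{CCCOOV} give a strongly polynomial algorithm for all networks by a reduction to linear exchange markets.

The number of phases can be exponential \citep{CCO}. It can even be infinite, a result that \citet{CCCOOV} attribute to \citet{MOY}. We know the latter manuscript only through this citation and claim no priority for the phenomenon. These examples limit the phase-by-phase method, but they do not exclude other algorithms. For instance, phases that shrink geometrically can be summed in closed form. For the different concept of instantaneous dynamic equilibria, \citet{GH} prove that several decision problems are NP-hard.

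Undecidability is known for other piecewise linear systems, among them systems with piecewise constant derivatives \citep{AMP} and the Skorokhod problem \citep{GK}. We borrow two standard ideas from this literature: the simulation of a machine by iterating a piecewise linear map \citep[see][]{KCG}, and the use of shrinking steps to fit an infinite computation into bounded time \citep[see][]{B}. The first three blocks of the network in Section~\ref{sec:clock} adapt an example of \citet{CCO} in which the outflow rate overshoots the inflow rate.

\paragraph{Our contribution.}
We show that no algorithm computes dynamic equilibria exactly, even on one fixed two-terminal series-parallel graph with a constant inflow rate (Theorem~\ref{thm:main}). It is undecidable whether a given particle meets a given deadline. It is also undecidable whether a given arc is active for a given particle. Thus, although every thin flow is easy to compute, one cannot determine which thin flow problem has to be solved at a given time.

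The difficulty is that a series-parallel graph leaves no room for wiring. A series composition passes information only downstream, and the branches of a parallel composition communicate only through their common travel time. We therefore separate signals in time rather than in space. The travel time of one parallel composition performs a sequence of short excursions, and each excursion stores a number. Branches with two blocks act as timers that carry these numbers to later excursions. Which earlier excursion a timer reads is determined by a tangent line, and this geometry implements a stack. Two auxiliary results supply the inflow that drives the excursions: a series-parallel network with ten arcs and infinitely many phases (Theorem~\ref{thm:clock}), and a construction that turns its outflow into a prescribed self-similar waveform (Proposition~\ref{prop:generator}).

\paragraph{Structure of this paper.}
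Section~\ref{sec:model} defines the model. Section~\ref{sec:equilibria} states the two known facts on equilibria that we use and derives a local way to verify an equilibrium. Sections~\ref{sec:clock} and~\ref{sec:generator} construct the oscillation and the waveform. Section~\ref{sec:programs} expresses a counter machine as a program on two stacks. Section~\ref{sec:computer} simulates this program and proves the main theorem. Section~\ref{sec:conclusion} lists open questions.

\section{The model}\label{sec:model}

A \emph{network} is a directed acyclic multigraph $G=(V,A)$ with capacities $\nu_a>0$, transit times $\tau_a\ge0$, a source $s$, and a sink $t$. Every vertex lies on an $s$--$t$-path. The \emph{series composition} $G_1*G_2$ identifies the sink of $G_1$ with the source of $G_2$. The \emph{parallel composition} $G_1\parallel G_2$ identifies the two sources and the two sinks. A network is \emph{two-terminal series-parallel} if it arises from single arcs by these operations.

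From time zero on, flow enters at $s$ at a constant rate $\nu_0>0$. A \emph{flow over time} consists of inflow rates $f_a^+$ and outflow rates $f_a^-$ that conserve flow at all vertices other than $t$. The network is initially empty. The queue of $a$ has length $z_a(\vartheta)=\int_0^\vartheta f_a^+-\int_0^{\vartheta+\tau_a}f_a^-$, and
\[
f_a^-(\vartheta+\tau_a)=\begin{cases}\nu_a&\text{if }z_a(\vartheta)>0,\\ \min\{f_a^+(\vartheta),\nu_a\}&\text{otherwise.}\end{cases}
\]
A particle that enters $a$ at time $\vartheta$ leaves it at time $T_a(\vartheta)=\vartheta+z_a(\vartheta)/\nu_a+\tau_a$. The \emph{earliest times function} $\ell$ is given by
\[
\ell_s(\vartheta)=\vartheta,\qquad \ell_w(\vartheta)=\min_{a=(v,w)\in A}T_a\big(\ell_v(\vartheta)\big)\quad\text{for }w\ne s.
\]
An arc that attains the minimum is \emph{active} relative to $\vartheta$. The flow over time is a \emph{dynamic equilibrium} if, for every $a=(v,w)$, the rate $f_a^+$ vanishes at almost all times $\ell_v(\vartheta)$ for which $a$ is inactive relative to $\vartheta$. A \emph{phase} is a maximal interval on which $\ell$ is affine.

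\section{Dynamic equilibria}\label{sec:equilibria}

Given labels $\ell$, write $q_a=\ell_w-\ell_v-\tau_a$ for $a=(v,w)$. Let $\varrho^a=x_a'/\nu_a$ if $q_a>0$, and let $\varrho^a=\max\{\ell_v',x_a'/\nu_a\}$ if $q_a=0$. A static $s$--$t$-flow $x'$ on the arcs with $q_a\ge0$ is a \emph{normalized thin flow with resetting} with labels $\ell'$ if the following holds for all $w\neq s$: the label $\ell'_w$ is the minimum of $\varrho^a$ over the arcs $a$ entering $w$ with $q_a\ge0$, and every such arc with $x_a'>0$ attains the minimum.

\begin{theorem}[Characterization and uniqueness]\label{thm:known}\leavevmode
\begin{enumerate}[label=\roman*)]
\item \textup{(\citealp{CCL}; \citealp[Section~5]{K})} Let $\ell$ be locally absolutely continuous with $\ell_s(\vartheta)=\vartheta$, and let $\ell(0)$ be the vector of distances from $s$ with respect to $\tau$. Suppose that, almost everywhere, its derivative gives the labels of a normalized thin flow with resetting of value $\nu_0$. Then $\ell$ is the earliest times function of a dynamic equilibrium, whose active arcs are those with $q_a\ge0$.
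\item \textup{\citep{OSV}} For a constant inflow rate, all dynamic equilibria have the same earliest times function.
\end{enumerate}
\end{theorem}

It therefore suffices to exhibit one equilibrium. In all our networks, every vertex can be reached from $s$ along arcs of transit time zero. We assume this from now on.

\begin{definition}[Run]
A \emph{run} consists of locally Lipschitz functions $(\ell_v)_{v\in V}$ and $(x_a)_{a\in A}$ of a real parameter such that $q_a\ge0$ whenever $\tau_a=0$ and, almost everywhere, all $\ell_v'$ are positive, $x'$ is a static $s$--$t$-flow of positive value $|x'|$, and every arc $a=(v,w)$ satisfies
\begin{equation}\tag{R}\label{eq:run}
x_a'=0\ \text{ if }q_a<0,\qquad 0\le x_a'\le\nu_a\ell_w'\ \text{ if }q_a=0,\qquad x_a'=\nu_a\ell_w'\ \text{ if }q_a>0.
\end{equation}
Its \emph{inflow rate} at time $\ell_s$ is $|x'|/\ell_s'$, and its \emph{outflow rate} at time $\ell_t$ is $|x'|/\ell_t'$. The run \emph{starts empty} if all labels are initially zero. If such a run has inflow rate $R$ and outflow rate $\tilde R$ on $[0,\infty)$, then the network \emph{turns} $R$ into $\tilde R$.
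\end{definition}

In all runs below, the slopes of the labels and $|x'|$ are bounded and bounded away from zero. As \eqref{eq:run} is homogeneous, we may use any label or the cumulative flow as the parameter.

\begin{lemma}[Runs and equilibria]\label{lem:runs}
If $G_1$ turns $R$ into $\tilde R$ and $G_2$ turns $\tilde R$ into $\hat R$, then $G_1*G_2$ turns $R$ into $\hat R$. If a run starts empty and has constant inflow rate $\nu_0$, then its labels, parametrized by $\ell_s$, form the earliest times function of the dynamic equilibrium.
\end{lemma}

\begin{proof}
Parametrize both runs by the cumulative flow. Their labels then agree at the common vertex, which gives the first claim. For the second, note that $\ell_v'=\ell_w'$ almost everywhere on the set where $q_a=0$. So \eqref{eq:run} gives $\varrho^a=\ell_w'$ for every arc $a=(v,w)$ with $q_a\ge0$. Every $w\ne s$ is entered by such an arc, and Theorem~\ref{thm:known} applies.
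\end{proof}

\begin{definition}[Block]
Let $0\le c<c'$. The \emph{block} $\blk c{c'}$ with \emph{threshold} $\tau\ge0$ consists of two parallel arcs from a vertex $v$ to a vertex $w$. The \emph{base arc} has capacity $c$ and transit time zero; it is omitted if $c=0$. The \emph{switching arc} has capacity $c'-c$ and transit time $\tau$. In a run, the \emph{gap} of the block is $g=\ell_w-\ell_v-\tau$, and its \emph{throughput} $\varphi$ is the sum of $x_a'$ over its arcs, divided by $\ell_w'$.
\end{definition}

The flow through a block can be split so that \eqref{eq:run} holds whenever $g\ge-\tau$ and
\begin{equation}\tag{B}\label{eq:block}
\varphi=c\ \text{ if }g<0,\qquad c\le\varphi\le c'\ \text{ if }g=0,\qquad \varphi=c'\ \text{ if }g>0.
\end{equation}
The same is true if the block is \emph{idle}, meaning that $\ell_v=\ell_w$ and $\varphi$ is at most the total capacity of its arcs of transit time zero. In $\blk c\infty$, the symbol $\infty$ stands for a fixed rational number that exceeds all throughputs in this paper. The gap of such a block will never be positive.

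\section{A network with infinitely many phases}\label{sec:clock}

Our first network, the \emph{clock}, is shown in Figure~\ref{fig:clock}. Let $\rho=20/(4005\cdot7298)$, and define the rational numbers $\sigma_1\approx2.44$ and $\sigma_2\approx90.2$ by
\begin{align}
(\sigma_1-2)+\tfrac1{45}(\sigma_1-20)+\big(\tfrac1{4005}+40\rho\big)(\sigma_1-180)&=0,\label{eq:sigma1}\\
(\sigma_2-\sigma_1)\big(1+\tfrac1{45}+\tfrac1{4005}\big)&=180-\sigma_2.\label{eq:sigma2}
\end{align}
Let $\mu=21/(\sigma_2-22\sigma_1)>0$, and define the inflow rate $\nu_0$ and a number $\beta\in(22,180)$ by
\begin{equation}\label{eq:source}
\nu_0=1+\mu\sigma_1,\qquad 22\nu_0=1+\mu\sigma_2,\qquad \beta\nu_0=1+180\mu.
\end{equation}
The first two equations are equivalent by the choice of $\mu$. Finally, put
\[
L_1=\frac4{200-1/\nu_0},\quad L_3=\frac2{\beta-20},\quad L_2=\frac{22+18L_3}{2-1/\nu_0},\quad \tau_4=178(L_2+L_3),\quad \tau_6=180-\sigma_2.
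\]
The clock consists of the blocks
\[
B_1=\blk{\tfrac1{200}}\infty,\ \ B_2=\blk0{\tfrac1{20}},\ \ B_3=\blk0{\tfrac9{20}},\ \ B_4=\blk{\tfrac1{180}}\infty,\ \ B_5=\blk0{\tfrac1{\sigma_1}},\ \ B_6=\blk{\tfrac1{\sigma_2}}\infty
\]
with thresholds $4,0,4,\tau_4,0,\tau_6$, and of a \emph{bypass} arc with capacity $\mu$ and transit time $4+(180-1/\nu_0)L_2$. It has six vertices and ten arcs.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[>=stealth,x=1.9cm,y=1cm]
\node (a) at (0,0) {$s$}; \node (u) at (1,0) {$u$}; \node (b) at (2,0) {$v_1$};
\node (c) at (3,0) {$v_2$}; \node (d) at (4,0) {$v_3$}; \node (e) at (5,0) {$t$};
\draw[->] (a)--node[below]{$B_1$}(u); \draw[->] (u)--node[below]{$B_2$}(b);
\draw[->] (a) to[bend left=30] node[above]{$B_3$} (b);
\draw[->] (b)--node[above]{$B_4$}(c); \draw[->] (c)--node[above]{$B_5$}(d);
\draw[->] (d)--node[above]{$B_6$}(e);
\draw[->] (a) to[bend right=35] node[above]{bypass} (e);
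\end{tikzpicture}
\caption{The clock $\big(((B_1*B_2)\parallel B_3)*B_4*B_5*B_6\big)\parallel\text{bypass}$.}
\label{fig:clock}
\end{figure}

The idea is that a slowdown and a speedup of the flow chase each other through the blocks. The bypass feeds both back from $t$ to $s$, because the rate at which $B_6$ discharges determines how the inflow is split. The blocks $B_1,B_2,B_3$ make up for the amplitude lost on the way.

\begin{theorem}[Clock]\label{thm:clock}
There are rational numbers $0<r_-<r_+$, $T_0>0$, and $\vartheta_-<\vartheta_+<\rho\vartheta_-<0$ such that the clock turns the constant $\nu_0$ into a rate that, at time $T_0+\vartheta$, is
\begin{enumerate}[label=\roman*)]
\item at most $r_-$ for $\vartheta<\vartheta_-$,
\item $r_+$ on $\rho^i(\vartheta_-,\vartheta_+)$ and $r_-$ on $\rho^i(\vartheta_+,\rho\vartheta_-)$ for all $i\ge0$, and
\item $r_+$ for $\vartheta>0$.
\end{enumerate}
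In particular, its dynamic equilibrium has infinitely many phases in a bounded interval.
\end{theorem}

\begin{proof}
We use the cumulative flow through $v_1$ as the parameter. The run begins with the stages $P_1,P_2,P_3$ of Table~\ref{tab:clock}. It then repeats $C_1,\dots,C_5$ infinitely often, with all lengths multiplied by $\rho^i$ in repetition $i\ge0$. After that it remains in stage $Z$. The block $B_3$ carries no flow in $P_1,C_2,C_3$, and it carries $9/10$ of the flow through $v_1$ in all other stages.

\begin{table}[ht]
\centering\footnotesize
\renewcommand{\arraystretch}{1.3}\setlength{\arraycolsep}{3.5pt}
$\begin{array}{c|c|cccccc|cccccc}
&\text{length}&s&u&v_1&v_2&v_3&t&g_1&g_2&g_3&g_4&g_5&g_6\\\hline
P_1&L_1&1/\nu_0&200&200&200&200&200&0&0&0&-\tau_4&0&-\tau_6\\
P_2&L_2&1/\nu_0&1/\nu_0&2&180&180&180&0&22{+}18L_3&22{+}18L_3&-178L_3&0&-\tau_6\\
P_3&L_3&\beta&20&2&180&180&180&-2&22&20&0&0&-\tau_6\\\hline
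C_1&1&22&20&2&2&\sigma_1&\sigma_2&-4&4&0&0&>0&<0\\
C_2&1/45&22&200&20&20&\sigma_1&\sigma_2&-2/45&0&-2/45&0&>0&<0\\
C_3&1/4005&22&200&200&180&\sigma_1&\sigma_2&0&0&0&-7298\rho&>0&0\\
C_4&40\rho&1&1&2&180&\sigma_1&\sigma_1&0&40\rho&40\rho&-178\rho&0&0\\
C_5&\rho&22&20&2&180&180&\sigma_2&-2\rho&22\rho&20\rho&0&0&-\rho\tau_6\\\hline
Z&\infty&1&1&2&2&\sigma_1&\sigma_1&0&>0&>0&0&>0&0
\end{array}$
\caption{The slopes of the labels in each stage, and the gaps $g_j$ of $B_j$ at its end.}
\label{tab:clock}
\end{table}

The gaps start at $(-4,0,-4,-\tau_4,0,-\tau_6)$, and the right half of the table follows by adding slopes. Equation \eqref{eq:sigma1} says that $g_5$ returns to zero at the end of $C_4$. Equation \eqref{eq:sigma2} says that $g_6$ returns to zero at the end of $C_3$. The gaps after $C_5$ are $\rho$ times those after $P_3$. Hence the repetitions fit together, and all gaps are zero when $Z$ begins. No gap falls below minus its threshold.

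Every gap is affine within a stage, so the table determines its sign. The throughputs are as follows.
\begin{itemize}[nosep]
\item $B_1$ has $\varphi=1/200$, except in $P_2,C_4,Z$, where $g_1=0$ and $\varphi\ge1/10$.
\item $B_2$ has $\varphi=1/20$, except in $P_1,C_3$, where it is idle.
\item $B_3$ has $g_3<0$ and $\varphi=0$ in $P_1,C_2,C_3$, and $g_3>0$ and $\varphi=9/20$ otherwise.
\item $B_4$ has $\varphi=1/180$, except in $P_1$, where it is idle, and in $C_1,C_2,Z$, where $g_4=0$ and $\varphi\ge1/20$.
\item $B_5$ has $\varphi=1/\sigma_1$, except in $P_1,P_2,P_3,C_5$, where it is idle.
\item $B_6$ has $\varphi=1/\sigma_2$, except in $P_1,P_2,P_3$, where it is idle, and in $C_4,Z$, where $g_6=0$ and $\varphi=1/\sigma_1$.
\end{itemize}
Thus every block is idle or satisfies \eqref{eq:block}.

The difference $\ell_t-\ell_s$ increases throughout and reaches the transit time of the bypass at the end of $P_2$. So the bypass carries no flow before that point and carries $\mu\ell_t'$ afterwards. The inflow rate is $\nu_0$ because $\nu_0\ell_s'=1$ in $P_1,P_2$, and $\nu_0\ell_s'=1+\mu\ell_t'$ in all later stages by \eqref{eq:source}.

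The outflow rate is $r_+=\mu+1/\sigma_1$ in $C_4$ and $Z$. It is $r_-=\mu+1/\sigma_2$ in the other stages $C_j$, and it is smaller in $P_1,P_2,P_3$. Let $T_0$ be the value of $\ell_t$ when $Z$ begins, which is a rational geometric sum.
\end{proof}

We call the particle at which $Z$ begins \emph{critical} and number the particles by cumulative flow, relative to the critical one. In what follows, we describe labels up to additive constants and call them \emph{local times}. At the terminals of our three networks, the critical particle passes at local time zero. Inside a network, the constants at the two ends of a block differ by its threshold. The gap of a block is then the difference of the two local times.

\section{Prescribing the outflow rate}\label{sec:generator}

A function $R$ on $(-\infty,0)$ is \emph{$\rho$-periodic} if $R(\rho\omega)=R(\omega)$. A function $y$ is \emph{self-similar} if $y(\rho\omega)=\rho y(\omega)$.

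Let $\Lambda(x)$ be the local time at which particle $x$ leaves the clock, and let $\Lambda(x_\pm)=\vartheta_\pm$. On $[x_-,0)$ the function $\Lambda$ is self-similar, and we extend it in this way to all $x<0$. It has slope $1/r_+$ on \emph{fast} stretches and slope $1/r_-$ on \emph{slow} stretches. The average slope $\Lambda(x)/x$ lies strictly between these two values and increases on $[x_-,x_+]$.

Fix a rational $c$ such that $1/c$ lies strictly between $\Lambda(x_-)/x_-$ and $\Lambda(x_+)/x_+$. Then $r_-<c<r_+$. The self-similar function
\[
y^\circ(\omega)=\omega-\Lambda(c\omega)
\]
increases from a negative to a positive value on each fast stretch, and it decreases to a negative value on each slow stretch. Let $\omega_0$ be its zero in $(x_-/c,x_+/c)$, and let $\omega_1<\rho\omega_0$ be its next zero.

\begin{proposition}[Generator]\label{prop:generator}
Let $I=[d_0,d_1]$ and $\omega_2$ satisfy $d_0<\omega_0<d_1<\omega_1<\omega_2<\rho d_0$, and let $N\ge2$. There are $\varepsilon_0>0$ and a two-terminal series-parallel graph with the following property. Let $R$ be a $\rho$-periodic step function with rational values and rational breakpoints $p_0<\dots<p_N=\rho p_0$ in one period. Assume that
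\begin{itemize}[nosep]
\item $|R-c|\le\varepsilon_0$, $I\subseteq[p_0,p_1]$, and $p_2\ge\omega_2$, and
\item the value $R_{\min}$ on $(p_0,p_1)$ is smaller than the values on the other $N-1$ pieces.
\end{itemize}
Then one can compute rational capacities and transit times on the graph such that it turns the outflow rate of the clock into a rate that, in local time, is at most $R_{\min}$ before $\omega_0$, equal to $R$ on $(\omega_0,0)$, and equal to a constant $R_\infty\in[\max R,r_+)$ after $0$.
\end{proposition}

\begin{proof}
We first choose a rational $\omega_*<\omega_0$ close to $\omega_0$, and then $\varepsilon_0$ small. The parameter of the run is the local time $\omega$ at the sink. Put $X(\omega)=-\int_\omega^0R$. The local time at the source has to be $\Lambda(X(\omega))$. Let
\[
y(\omega)=\omega-\Lambda(X(\omega))\qquad\text{and}\qquad m=-y(\omega_*).
\]
As $\varepsilon_0\to0$, the function $y$ tends to $y^\circ$ uniformly on compact sets. Its slopes tend to $1-c/r_+>0$ on fast stretches and to $1-c/r_-<0$ on slow ones. So $m$ is positive and as small as we like. The constants in the terms $O(m)$ below depend only on the clock, $I$, and $\omega_2$.

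\step{One pulse}
Let $[e,f]=[p_i,p_{i+1}]$ with $1\le i<N$, and let $\chi$ be the $\rho$-periodic indicator function of this interval. We construct a series of three blocks whose outflow rate is $w(1+\eta\chi)$, where $w>0$ is arbitrary. Define $\eta$ and $\bar\sigma$ by
\[
\frac{\eta}{1+\eta}\,(e-\omega_*)=m,\qquad \bar\sigma=1+\frac{\rho m}{\rho\omega_*-f}.
\]
Since $e\ge d_1$ and $f\le\rho d_0$, both $\eta$ and $\bar\sigma-1$ are positive and $O(m)$. Let $\xi(\omega)$ be a primitive of $1+\eta\chi$. We define the local times $z_1,z_2$ of the two inner vertices on $[\omega_*,\rho\omega_*]$ and extend them self-similarly.

Let $z_2(\omega_*)=\omega_*+m$. With respect to $\xi$, give $z_2$ the slope $1/(1+\eta)$ on $[\omega_*,f]$ and the slope $\bar\sigma$ on $[f,\rho\omega_*]$. Then $\omega-z_2$ rises from $-m$ to $0$ on $[\omega_*,e]$, vanishes on $[e,f]$, and falls to $-\rho m$ on $[f,\rho\omega_*]$.

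Extend the last piece of $z_2$ backwards as $L(\omega)=f+\bar\sigma\,(\xi(\omega)-\xi(f))$. The function $L-\Lambda\circ X$ differs from $y$ by $O(m)$ in value and in slope. It thus has a zero $\omega^*<\omega_2\le f$ close to $\omega_1$, and this zero is rational. Let $z_1=L$ on $[\omega^*,\rho\omega_*]$. On $[\omega_*,\omega^*]$, let $z_1$ be the affine function of $\xi$ that joins $z_2(\omega_*)$ to $L(\omega^*)$, and call its slope $\underline\sigma$. We have $\underline\sigma=1+O(m)$. Moreover, $L(\omega^*)<z_2(\omega^*)$ gives $\underline\sigma<1/(1+\eta)$.

We claim that the flow $w\xi$ and these labels satisfy \eqref{eq:block} in
\[
\blk{w/\bar\sigma}{w/\underline\sigma}*\blk0{w(1+\eta)}*\blk w\infty.
\]
The third block has throughput $w$, except on $[e,f]$, where its gap is zero. The second block has a positive gap and throughput $w(1+\eta)$ on $(\omega_*,f)$. On $(f,\rho\omega_*)$ it has gap zero and throughput $w/\bar\sigma$. The gap $z_1-\Lambda\circ X$ of the first block has slope $y'+O(m)$, so it increases on fast stretches and decreases on slow ones. It vanishes at $\omega_*$ and $\rho\omega_*$, which lie in consecutive fast stretches, and at $\omega^*$, which lies in the slow stretch between them. Hence it is positive on $(\omega_*,\omega^*)$, where the throughput is $w/\underline\sigma$, and negative on $(\omega^*,\rho\omega_*)$, where the throughput is $w/\bar\sigma$. This proves the claim.

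\step{All pulses}
Take one such branch for each $i=1,\dots,N-1$, and choose $w_i$ such that $w_i\eta_i$ is the value of $R-R_{\min}$ on $(p_i,p_{i+1})$. As $\eta_i\ge m/|d_0|$, the weights $w_i$ tend to zero with $\varepsilon_0$. Compose the branches in parallel with one more arc of transit time zero and capacity $R_{\min}-\sum_iw_i>0$, which operates at capacity. The total outflow rate on $[\omega_*,0)$ is $R$.

\step{The start}
Let $R_0=R_{\min}-\sum_iw_i+\sum_iw_i/\bar\sigma_i$. Then $r_-<R_0\le R_{\min}<r_+$ for small $\varepsilon_0$. Put
\[
H=\Big(\frac1{R_0}-\frac1{r_+}\Big)\big(X(\omega_*)-x_-\big),
\]
and give the three blocks of each branch the thresholds $H$, $0$, and $m$. The paths of transit time zero have total capacity $R_0$. So the network stays idle up to particle $x_-$. From then on, the inflow rate is $r_+$ and the outflow rate is $R_0$. Queues grow on the extra arc and on the base arcs of the first blocks, while all other blocks remain idle. At particle $X(\omega_*)$, the travel time has reached $H$. Every branch then has the gaps $(0,0,-m)$, as the run above requires.

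It remains to check that the gaps of the first blocks stay at least $-H$ and that the travel time $H+m+y$ stays non-negative. As $\omega_*\to\omega_0$ and $\varepsilon_0\to0$, the number $H$ tends to $H^\circ=-y^\circ(x_-/c)>0$. The minimum of $y^\circ$ on $[\omega_0,0)$ is only $-\rho H^\circ$. So both bounds hold. The gaps of the third blocks are at least $-m$ by construction.

\step{The end}
All gaps are zero at the critical particle, and the inflow rate is $r_+$ afterwards. Let each branch have outflow rate $w_i(1+\eta_i)$ for $\omega>0$. The total is $R_\infty=R_{\min}+\sum_iw_i\eta_i$, which is at least $\max R$ and close to $c$. The four labels of a branch have the slopes $R_\infty/r_+<(1+\eta_i)\underline\sigma_i<1=1$ with respect to $\omega$. The first two gaps grow and the third stays zero, in accordance with \eqref{eq:block}.
\end{proof}

\section{Stack programs}\label{sec:programs}

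A \emph{circuit} is a map $\R^n\to\R^n$ that is composed of additions, sign changes, positive parts $\pos{\cdot}$, and multiplications by positive constants.

\begin{lemma}[Counter machines]\label{lem:counter}
There are $n$ and a circuit $\Gamma_k\colon\R^n\to\R^n$ that depends on an integer $k\ge1$ only through its single multiplication, which is by $k$, and that has the following property. There is an undecidable set $\mathcal H$ of positive integers such that, for every vector $u$ with only negative entries, all iterates $\Gamma_k^i(u)$ with $i\ge1$ are non-negative, and one of them has a positive last entry if and only if $k\in\mathcal H$.
\end{lemma}

\begin{proof}
By \citet{M}, there is a machine with two counters for which the set $\mathcal H$ of all $k$ such that it halts from the counter values $(k,0)$ is undecidable. Each non-halting state either increments a counter, or tests a counter for zero and decrements it if it is positive.

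Use one coordinate for each counter and one coordinate $p_j$ for each state $j$, with the halting state last. For $\lambda>0$, encode a configuration by $\lambda$ times the counter values and $\lambda$ times the indicator vector of the state. One step of the machine is then performed by a circuit $F$ that sums the following contributions. An increment in state $j$ adds $p_j$ to the counter and to the next state. For a test in state $j$ of a counter with coordinate $\kappa$, let $o_j=\pos{p_j-\kappa}$. Add $o_j$ to the successor for the zero case. Add $p_j-o_j$ to the other successor, and subtract it from the counter. The halting state is its own successor.

Let $u^0$ encode the initial configuration with $\lambda=1$, and put $\Gamma_k(u)=F\big(\pos u+\pos{-u_1}\,u^0\big)$. If $u$ is negative, then $\Gamma^i_k(u)$ encodes the configuration after $i$ steps, with $\lambda=-u_1$.
\end{proof}

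We evaluate circuits on two stacks of real numbers, the \emph{lower} and the \emph{upper} stack. The bottom entry of each stack is its \emph{root}. Roots are never read or popped.

\begin{definition}[Instructions]
The following instructions push onto one stack. Here $u$ and $u'$ denote the top and the second entry of the other stack, and the entries that are read are the \emph{sources} of the new entry.
\begin{itemize}[nosep]
\item \emph{Copy} with factor $\alpha>0$ pushes $\alpha u$.
\item \emph{Rectify} pushes $\pos u$.
\item \emph{Add} pushes $u+u'$ and removes $u$.
\item \emph{Root} applies to a stack that holds only its root, and replaces it by a new root with value $u$.
\item \emph{Negate} pushes $u$ onto the lower stack and then $-u$ onto the upper stack. The second of these entries is a \emph{mirror} entry. All other entries are \emph{ordinary}.
\end{itemize}
In addition, \emph{pop} removes the top entry of a stack.
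\end{definition}

\begin{lemma}[Frame]\label{lem:frame}
Suppose the upper stack holds $u_1,\dots,u_n$ above its root, with $u_n$ on top, and the lower stack holds only its root. There is a sequence of instructions, called a \emph{frame}, that produces the same arrangement with $\Gamma_k(u)$ in place of $u$. It consists of
\begin{enumerate}[label=\textup{(F\arabic*)},nosep]
\item a root instruction on the lower stack,
\item $n$ copies with factor $1$ onto the lower stack, each followed by a pop on the upper stack,
\item a root instruction on the upper stack, and
\item further instructions other than root instructions.
\end{enumerate}
The frame is independent of $k$, except that one factor is $k$. All other factors are $1$.
\end{lemma}

\begin{proof}
List the entries other than roots, first the lower stack from bottom to top and then the upper stack from top to bottom. A copy followed by a pop moves the boundary between the two stacks by one position. So we can delete any entry $u$ of the list, or insert $\alpha u$, $\pos u$, or $-u$ next to it. We can also replace two neighbors $(u,u')$ by $(u,u+u')$ or by $(u+u',u')$. This allows us to exchange neighbors:
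\[
(u,u')\to(u,u+u')\to(-u,u+u')\to(u',u+u')\to(-u',u+u')\to(-u',u)\to(u',u).
\]
With these operations, (F4) can evaluate any circuit.
\end{proof}

\section{Computation in series-parallel networks}\label{sec:computer}

The third network, the \emph{computer}, is the parallel composition of one block $\blk{c_0}{c_1}$ and several timers. A \emph{timer} has a \emph{slope} $\kappa\in(0,1)$ and a \emph{step} $h>0$, and it is of one of two types:
\begin{align*}
\text{lower timer:}\quad&\blk0{w+h}*\blk w\infty\quad\text{with }w=h/\kappa-h,\\
\text{upper timer:}\quad&\blk w\infty*\blk0{w+h}\quad\text{with }w=h/\kappa.
\end{align*}
Let $C_-=c_0+\sum w$ and $C_+=c_1+\sum(w+h)$, where the sums range over all timers.

We parametrize runs by the local time $\omega$ at the sink, and write $\omega-y(\omega)$ for the local time at the source. We call $y$ the \emph{delay}. If $R$ and $\Phi$ are the inflow and the outflow rate that a particle experiences, then
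\begin{equation}\label{eq:delay}
y'=1-\Phi/R.
\end{equation}
For a lower and an upper timer, respectively, put
\[
g(\omega)=\min\Big\{0,\ \min_{\omega'\le\omega}\big(y(\omega')+\kappa(\omega-\omega')\big)\Big\},\qquad
g(\omega)=\max\Big\{0,\ \max_{\omega'\le\omega}\big(y(\omega')-\kappa(\omega-\omega')\big)\Big\},
\]
where $\omega'$ ranges over the domain of $y$. A timer is \emph{running} if $g\ne0$. Let $H_-$ and $H_+$ be the sums of the steps of the running lower and upper timers, respectively.

\begin{lemma}[Timers]\label{lem:timers}
Let $y$ be Lipschitz continuous with $\sup y'<1$. Give the block $\blk{c_0}{c_1}$ the gap $y$, and give the two blocks of each timer the gaps $y-g$ and $g$. An outflow rate $\Phi$ can be distributed over the branches such that \eqref{eq:block} holds in all blocks, provided that
\begin{equation}\label{eq:law}
\Phi=C_-+H_+\ \text{ if }y<0,\qquad C_-+H_+\le\Phi\le C_+-H_-\ \text{ if }y=0,\qquad \Phi=C_+-H_-\ \text{ if }y>0.
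\end{equation}
\end{lemma}

\begin{proof}
The inner vertex of a timer has local time $\omega-g$. So the throughput of its first block is its outflow rate divided by $1-g'$. All statements below hold almost everywhere.

For a lower timer we have $g\le\min\{0,y\}$. While it is running, give it the outflow rate $w$. If $g<y$, then $g'=\kappa$, and the first block has throughput $w/(1-\kappa)=w+h$. If $g=y$, then $g'\le\kappa$, and this throughput is at most $w+h$. While the timer is not running, $g'=0$. Then the outflow rate $w+h$ satisfies \eqref{eq:block} if $y>0$, and every rate in $[w,w+h]$ does so if $y=0$.

For an upper timer we have $g\ge\max\{0,y\}$. While it is running, give it the outflow rate $w+h$. If $g>y$, then $g'=-\kappa$, and the first block has throughput $(w+h)/(1+\kappa)=w$. If $g=y$, then $g'\ge-\kappa$, and this throughput is at least $w$. While the timer is not running, the outflow rate $w$ satisfies \eqref{eq:block} if $y<0$, and every rate in $[w,w+h]$ does so if $y=0$.

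All lower timers are running if $y<0$, and all upper timers are running if $y>0$. Summing over the branches gives \eqref{eq:law}.
\end{proof}

Each entry of the lower stack will be an excursion of $y$ below zero, and each entry of the upper stack an excursion above zero. A timer stops running when a line of slope $\pm\kappa$ through the tip of an earlier excursion reaches zero. We now arrange the excursions so that the decisive one always belongs to the top of the stack.

Let $J=(\max\{\omega_1,\omega_0/3\},\rho\omega_0)$. We assign increasing times to the instructions of frame $0$, namely $\omega_0$ to (F1) and times in $J$ to all others. We also fix a small $\delta>0$. Let $\theta_j$ be the time of the instruction that pushes entry $j$. Its \emph{birth time} $b_j$ is $\theta_j+\delta$ if $j$ is ordinary and $\theta_j+3\delta$ if $j$ is a mirror entry. The \emph{window} of an ordinary entry is $W_j=[\theta_j-2\delta,\theta_j+2\delta]$. Frame $i\in\mathbb Z$ is a copy of frame $0$ with all times, including $\delta$, multiplied by $\rho^i$.

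If $j$ is not a root, its \emph{parent} $\pi$ is the entry below it, and its \emph{death time} $d_j$ is the time of the instruction that removes it. Define the \emph{size} of $j$ by
\[
m_j=|b_j|\ \text{ if $j$ is a root},\qquad m_j=m_\pi\,\frac{d_j-b_j}{d_j-b_\pi}\ \text{ otherwise.}
\]
The \emph{horizon} of a stack at time $\omega<0$ is the maximum of $s_j(\omega)=m_j/(\omega-b_j)$ over all entries $j$ of that stack with $b_j<\omega$, including those that have been removed.

\begin{lemma}[Schedule]\label{lem:schedule}
There are rational instruction times such that the following holds for all sufficiently small $\delta$.
\begin{enumerate}[label=\roman*)]
\item The horizon exceeds $1$ and is attained only by the top entry, except that an entry and its parent both attain it at the death time of the former. Moreover, $m_j<|b_j|$ unless $j$ is a root.
\item For an ordinary entry $j$, let $S_j$ be the horizon of the other stack. It is continuous and strictly decreasing on $W_j$. The intervals $S_j(W_j)$ are pairwise disjoint for the ordinary entries $j$ of frame $0$ that belong to the same stack.
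\item If an entry $j$ of frame $0$ is followed by a mirror entry, then the horizon of the lower stack on $(b_j,\theta_j+4\delta]$ lies above all intervals in ii).
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b_i<b_j<\omega$. The difference $s_j(\omega)-s_i(\omega)$ has the sign of $m_j(\omega-b_i)-m_i(\omega-b_j)$, which is affine in $\omega$ and positive at $b_j$. It vanishes at $d_j$ if $i$ is the parent of $j$, and at $0$ if $i$ and $j$ are both roots. So an entry beats its parent before its death and loses afterwards, and a root beats all earlier roots at negative times. Following parents shows that the top entry beats all others. Roots satisfy $s_j(0)=1$, so the horizon exceeds $1$, and all other entries satisfy $s_j(0)<1$. This gives i).

For ii), first let $\delta=0$. We choose the times such that the numbers $S_j(\theta_j)$ are pairwise distinct. Reserve disjoint open intervals in $J$ for the instructions after (F1), and fix the times of all instructions that remove nothing. Each remaining time is the death time of exactly one entry, up to scaling by $\rho$.

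Go through the entries $i$ of frame $0$ other than roots in the order of their birth, and choose $d_i$. At this point the size and birth time of the parent are known. So is $b_i$: if $i$ is pushed by an add instruction, then $b_i$ is the death time of an earlier entry of the same frame. The choice of $d_i$ determines $S_j(\theta_j)$ for exactly those $j$ that are pushed while $i$ is on top of the other stack. If $j$ is pushed by the add instruction that removes $i$, this number is $m_\pi/(d_i-b_\pi)$. Otherwise it is $m_i/(\theta_j-b_i)$. Each of these numbers is strictly monotone in $d_i$. They differ from each other, since they are values of $s_i$ at different times. So all but finitely many choices of $d_i$ avoid the numbers determined earlier.

Since horizons are invariant under scaling by $\rho$, this treats every ordinary entry of a frame. Now ii) follows for small $\delta$ by continuity, as no entry of the other stack is born in $W_j$. In iii), the horizon is at least $m_j/(3\delta)$.
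\end{proof}

We now specify the computer and its inflow rate. Number the entries $0,1,2,\dots$ in the order of their birth, starting with the lower root of frame $0$. Choose a rational $\delta$ so small that Lemma~\ref{lem:schedule} holds and that the intervals from $2\delta$ before to $5\delta$ after the instructions are pairwise disjoint, where $\delta$ is scaled in each frame. We also require that these intervals lie in $J$ for the instructions of frame $0$ after (F1), that $\omega_0+\delta<\omega_1$, and that $m_j<m_0/2$ for all $j\ge1$. The last condition holds for small $\delta$ because $m_j\le|b_j|<|\omega_0|/3$.

After $\delta$, we choose a large $K$, a small $\varepsilon$, and a small $\gamma$, all rational and in this order. None of them depends on $k$. The constants in the terms $O(\gamma)$ may depend on all earlier choices, but not on $k$ or on the frame. In formulas with two signs, the upper sign refers to the upper stack.

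\step{The slopes}
For every ordinary entry $j$ of frame $0$ and each of its sources $i$, choose a \emph{reading time} $e_{ij}$. It is $\theta_j-\delta$ for a rectify instruction. For an add instruction, it is $\theta_j-\delta/2$ for the top entry and $\theta_j+\delta/2$ for the second entry. In all other cases it is $\theta_j$. By Lemma~\ref{lem:schedule}, the source $i$ alone attains the horizon at $e_{ij}$.

Introduce a \emph{reader} of $j$, which is a timer of the type of $i$ with slope $\kappa_{ij}=\varepsilon S_j(e_{ij})>\varepsilon$. The same timer serves the copies of $i$ and $j$ in all frames. Add one more lower timer, the \emph{flag}, with slope $\varepsilon$ and step $\gamma$. We will choose $c_0$ and $c_1$ such that $C_\pm=c\pm K\varepsilon$.

A timer is \emph{scheduled} at time $\omega$ if its slope is less than $\varepsilon$ times the horizon of its stack. Let $\Phi_j$ be the outflow rate on $W_j$ that \eqref{eq:law} prescribes if $\pm y>0$ and exactly the scheduled timers are running. By Lemma~\ref{lem:schedule}~ii), the only timers that change their status within $W_j$ are the readers of $j$. They cease to be scheduled at their reading times.

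\step{The steps}
Define scales by $\lambda_0=1$, by $\lambda_j=\lambda_{j-1}/2$ for mirror entries, and by $\lambda_j=\gamma\lambda_{j-1}/k$ for ordinary entries. Let $\alpha_{ij}\in\{1,k\}$ be the factor with which $j$ reads $i$. The \emph{gain} $G_{ij}=\alpha_{ij}\lambda_j/\lambda_i$ is at most $\gamma$ and is the same in all frames. Give the reader the step
\begin{equation}\label{eq:step}
h_{ij}=\frac{G_{ij}\,\Phi_j(b_j)}{1/\kappa_{ij}\pm1},
\end{equation}
where the sign is that of the source $i$. This definition is not circular. The rate $\Phi_j(b_j)$ involves only timers of slope less than $\varepsilon S_j(b_j)<\kappa_{ij}$, so the steps can be computed in the order of increasing slopes. All numbers $h$ and $w$ are $O(\gamma)$. Hence the capacities $c_0,c_1$ that yield $C_\pm=c\pm K\varepsilon$ satisfy $0<c_0<c_1$.

Give the block $\blk{c_0}{c_1}$ and all blocks $\blk w\infty$ the threshold $\varepsilon m_0$, and give all other blocks the threshold zero.

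\step{The inflow rate}
The inflow rate $R$ is $\rho$-periodic and equals $c$ outside of one \emph{pulse} for each entry. We describe frame $0$. The pulse of an ordinary entry $j$ occupies the local times $[\theta_j-\delta,\,b_j\mp\varepsilon m_j]$ at the source. Its rate is constant, and its total flow is $\int_{\theta_j-\delta}^{b_j}\Phi_j$. So if the outflow rate is $\Phi_j$, the pulse moves $(\omega,y)$ from $(\theta_j-\delta,0)$ to $(b_j,\pm\varepsilon m_j)$. Its rate is
\begin{equation}\label{eq:pulse}
C_\pm\,\frac{2\delta}{2\delta\mp\varepsilon m_j}+O(\gamma),
\end{equation}
which is above $C_+$ for the upper stack and below $C_-$ for the lower stack.

The pulse of a mirror entry $j+1$ follows that of $j$ immediately and has two pieces. Let $\Phi_-=\Phi_j(b_j)$, and let $\Phi_+$ be $C_+$ minus the steps of all lower timers. The first piece has the rate $R'$ given by
\begin{equation}\label{eq:mirror}
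\frac1{R'}=\frac2{\Phi_+}-\frac1{\Phi_-}.
\end{equation}
Follow \eqref{eq:delay} from $(b_j,-\varepsilon m_j)$, with $\Phi=\Phi_-$ while $y<0$ and $\Phi=\Phi_+$ afterwards. The first piece ends when $y$ reaches $\varepsilon m_{j+1}/2$. The second piece has the constant rate and the length that continue this solution to $(b_{j+1},\varepsilon m_{j+1})$.

For small $\varepsilon$ and $\gamma$, we have $|y'|\ge K\varepsilon/(2c)$ during the first piece of a mirror pulse. The same bound holds whenever $y\ne0$ and the inflow rate is $c$. We choose $K$ so large that this bound exceeds all slopes of timers, and that at this speed a distance of $2\varepsilon m_0$ is covered in time less than $\delta/2$. Both pieces of a mirror pulse then have rates above $C_+$.

The rate $R$ has a fixed number $N$ of pieces per period, and it tends to $c$ as $\varepsilon,\gamma\to0$. By \eqref{eq:pulse}, the pulse of entry $0$ has the strictly smallest rate, and it covers $I=[\omega_0-\delta,\omega_0+\delta]$. The next pulse begins at a fixed time $\omega_2>\omega_1$. Hence Proposition~\ref{prop:generator} applies to $R$.

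\begin{lemma}[Simulation]\label{lem:simulation}
Feed the computer with the rate provided by Proposition~\ref{prop:generator}. Up to the critical particle, it has a run that starts empty and in which the last particle of the pulse of entry $j\ge0$ has the delay $\pm(\varepsilon m_j+\lambda_ju_j)$. Here $u_0=0$, the entries pushed by \textup{(F2)} in frame $0$ have $u_j<0$, and all later $u_j$ are the values that the instructions compute from these.
\end{lemma}

\begin{proof}
Until the end of the pulse of entry $0$, the inflow rate is below $C_-$, which is the capacity of the paths of transit time zero. So the computer stays idle. Its delay is then $-\varepsilon m_0$, and its gaps are those of Lemma~\ref{lem:timers} for a function $y$ whose domain begins at $b_0$.

We continue by solving \eqref{eq:delay} and \eqref{eq:law}. Write $\Delta_j=\lambda_ju_j$. We show by induction that the entries have the claimed delays, that $|\Delta_j|=O(\gamma)\rho^i$ in frame $i$, and that $y$ has the following shape. During the pulse of an ordinary entry, $y$ moves monotonically away from zero. It then returns to zero with $|y'|$ larger than all slopes of timers. There it stays until the next pulse, which is consistent with \eqref{eq:law} because $C_-+H_+<c<C_+-H_-$. The only exception is a mirror pulse, during which $y$ crosses zero and keeps rising until the pulse ends. This shape follows from the bounds on the rates above, since $H_\pm=O(\gamma)$.

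\step{Which timers are running}
The excursion of entry $j$ has its tip at $\omega=b_j\pm\Delta_j$. In view of the shape of $y$, only the tips matter in the definition of $g$. Consider a lower timer while $y\ge0$, or an upper timer while $y\le0$. If its slope is $\kappa$, it is running at time $\omega$ if and only if $\omega<E_j(\kappa)$ for some earlier entry $j\ge0$ of its stack, where
\begin{equation}\label{eq:expiry}
E_j(\kappa)=b_j+\frac{\varepsilon m_j}\kappa+\Big(\frac1\kappa\pm1\Big)\Delta_j.
\end{equation}
If all $\Delta_j$ vanish, then $\omega<E_j(\kappa)$ means $\kappa<\varepsilon s_j(\omega)$. In this case the running timers are the scheduled ones, as soon as the stack has received its root of frame $0$. The missing entries of earlier frames do not matter, by Lemma~\ref{lem:schedule}~i).

For a reader, $\kappa>\varepsilon$, and the unperturbed value of $E_j(\kappa)$ is at most $(1-\varepsilon/\kappa)b_j<0$. So $\Delta_j$ changes it by a relative amount of $O(\gamma)$. By Lemma~\ref{lem:schedule}, each unperturbed reader is in one of three situations with respect to an ordinary entry of the opposite stack:
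\begin{itemize}[nosep]
\item some $E_j(\kappa)$ lies strictly beyond the window of that entry,
\item all $E_j(\kappa)$ lie strictly before the window, or
\item it is a reader of that entry, and the largest $E_j(\kappa)$ is the reading time and is attained only by the source.
\end{itemize}
Up to scaling by $\rho$, there are finitely many pairs of a reader and a window. So for small $\gamma$, the strict inequalities involved survive the perturbation. Likewise, by Lemma~\ref{lem:schedule}~iii), all lower readers are running throughout a mirror pulse.

For the flag, \eqref{eq:expiry} gives $E_j(\varepsilon)=(1/\varepsilon-1)\Delta_j$ at a lower root. This is non-negative, since $u_0=0$ and later lower roots are last entries of iterates of $\Gamma_k$. So the flag is running at all negative times, as scheduled.

\step{The entries of \textup{(F2)} in frame $0$}
No upper timer is running yet, so the outflow rate during such a pulse is $C_-$. The rate $\Phi_j$ is at least $C_-$, exceeds it by at most $O(\gamma)$, and is strictly larger before the reading time. Hence the last particle of the pulse leaves after $b_j$, by a margin of $O(\gamma)$. This means that $\Delta_j<0$ and $|\Delta_j|=O(\gamma)$.

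\step{Other ordinary entries}
The pulse of $j$ begins with $y=0$. During the pulse, the outflow rate agrees with $\Phi_j$, except that the reader with source $i$ stops running later than scheduled by the signed amount $(1/\kappa_{ij}\pm1)\Delta_i$.

If $j$ is on the upper stack, each unit of this postponement lowers the cumulative outflow by $h_{ij}$. The last particle of the pulse then leaves later by $h_{ij}/\Phi_j(b_j)$ per unit. If $j$ is on the lower stack, the cumulative outflow is raised instead, and the particle leaves earlier by the same amount. Its time at the source is fixed. In both cases, \eqref{eq:step} yields
\[
\Delta_j=\sum_iG_{ij}\Delta_i,\qquad\text{that is,}\qquad u_j=\sum_i\alpha_{ij}u_i,
\]
where $i$ ranges over the sources of $j$.

For a rectify instruction, the reading time is the very beginning of the pulse. If $\Delta_i<0$, the reader stops while $y$ is still zero, which has no effect on the pulse. So $\Delta_j=G_{ij}\pos{\Delta_i}$ and $u_j=\pos{u_i}$.

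The bound on $|\Delta_j|$ is preserved with the same constant if $2\gamma\le\rho$, because there are at most two sources, each from the same or the previous frame.

\step{Mirror entries}
Let $j+1$ be a mirror entry. Its pulse begins at the delay $-\varepsilon m_j-\Delta_j$. The outflow rate is $\Phi_-$ until $y$ reaches zero, which happens within $W_j$ and within the first piece. It is $\Phi_+$ afterwards. Per unit of flow, $y$ rises by $1/\Phi_--1/R'$ before the crossing and by $1/\Phi_+-1/R'$ after it. By \eqref{eq:mirror}, the second number is half of the first. So $\Delta_j$ changes the delay of the last particle of the first piece by $-\Delta_j/2$. This change persists during the second piece, where the outflow rate is constant. Hence $\Delta_{j+1}=-\Delta_j/2$ and $u_{j+1}=-u_j$. This completes the induction.

\step{The thresholds}
The gaps of the blocks with threshold zero are non-negative by the definition of $g$. During the first excursion, $y\ge-\varepsilon m_0$ and no upper timer is running. All later excursions have $|y|<\varepsilon m_0/2$. So the remaining gaps, which are $y$, the $g$ of lower timers, and the $y-g$ of upper timers, are at least $-\varepsilon m_0$. By Lemma~\ref{lem:timers}, we have constructed a run.
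\end{proof}

\begin{theorem}[Undecidability]\label{thm:main}
There are a two-terminal series-parallel graph $G$, a rational inflow rate $\nu_0$, and a rational time $\vartheta^*$ such that the following questions about the dynamic equilibrium are undecidable. The input consists of rational capacities and transit times on $G$ and a rational number $T$.
\begin{enumerate}[label=\roman*)]
\item Is $\ell_t(\vartheta^*+1)\le T$?
\item Is a certain fixed arc of $G$ active relative to $\vartheta^*$?
\end{enumerate}
\end{theorem}

\begin{proof}
Let $G$ be the series composition of the clock, the network of Proposition~\ref{prop:generator}, and the computer. This graph does not depend on $k$. Its capacities and transit times are computed from $k$ and finitely many fixed rational constants by arithmetic operations and comparisons.

Let $\vartheta^*$ be the departure time of the critical particle, which is rational and depends only on the clock. The critical particle reaches the sink of $G$ at the rational time $T^*=T_0+(H+m)+\varepsilon m_0$, with $H$ and $m$ as in the proof of Proposition~\ref{prop:generator}.

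We extend the run of Lemma~\ref{lem:simulation} beyond the critical particle. The delay tends to zero as $\omega\to0$. All values $E_j(\kappa)$ of the readers are negative, so no reader is running at time $0$. The values $E_j(\varepsilon)$ of the flag are negative unless $j$ is a root, by Lemma~\ref{lem:schedule}~i) and the bound on $\Delta_j$. The flag therefore keeps running until the time
\[
E^*=\Big(\frac1\varepsilon-1\Big)\sup\{\lambda_ju_j\colon j\ge0\text{ is a lower root}\}\ge0.
\]
By Lemmas~\ref{lem:frame} and~\ref{lem:simulation}, the lower root of frame $i\ge1$ holds the last entry of $\Gamma_k^i(u)$ for a fixed negative vector $u$. So Lemma~\ref{lem:counter} shows that $E^*>0$ if and only if $k\in\mathcal H$.

For $\omega>0$, the inflow rate of the computer is $R_\infty>C_+$. Hence \eqref{eq:delay} and \eqref{eq:law} are solved by an increasing delay, with outflow rate $C_+-\gamma$ before $E^*$ and $C_+$ afterwards. By Lemma~\ref{lem:runs}, the three runs together form the dynamic equilibrium of $G$.

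The particle that departs at time $\vartheta^*+1$ has the number $\nu_0$. It arrives at time $T^*+\omega$, where
\[
C_+\,\omega-\gamma\min\{\omega,E^*\}=\nu_0.
\]
With $T=T^*+\nu_0/C_+$, the answer to i) is thus yes if and only if $E^*=0$. The second block of the flag has the gap $-\varepsilon E^*$ at the critical particle. So its switching arc is active relative to $\vartheta^*$ if and only if $E^*=0$. In both cases, the answer is yes exactly if $k\notin\mathcal H$.
\end{proof}

\section{Conclusion and outlook}\label{sec:conclusion}

Series-parallel structure makes the thin flow of a single phase easy to compute by recursion. We have shown that it does not make the equilibrium computable, even for a constant inflow rate on a fixed graph. No algorithm, whether it proceeds phase by phase or not, outputs a description of the equilibrium from which arrival times can be compared with rational deadlines.

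The theorem concerns exact comparisons. If the simulated machine halts late, the arrival time changes by an extremely small amount. Our construction therefore leaves open how hard it is to approximate arrival times in series-parallel networks up to a given additive error.

The three networks also differ in how deeply they nest compositions. The generator and the computer are parallel compositions of series of blocks, and only the clock goes deeper. We do not know whether a parallel composition of series of blocks can have infinitely many phases in bounded time when its inflow rate is constant. If it cannot, such networks would be a natural class on which the method of \citet{KS} is an exact algorithm.

\end{document}
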